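\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bS}{\mathbf{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\sxc}{sxc}
\DeclareMathOperator{\MATCH}{MATCH}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem*{rem}{Remark}

\title{Optimal lower bounds on semidefinite\\ approximations of the matching polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Edmonds' inequalities for odd sets of size $O(1/\varepsilon)$ approximate the matching polytope of $K_n$ within a factor $1+\varepsilon$, using $n^{O(1/\varepsilon)}$ constraints. It is natural to ask whether \emph{semidefinite programming} can do better. We show that it cannot, at any level of accuracy, up to a constant in the exponent. With $k=\min(1/\varepsilon,n)$, the smallest semidefinite program achieving the factor $1+\varepsilon$ has size $(2n/k)^{\Theta(k)}$. No symmetry or block structure is assumed. The bound was known for linear programs by a theorem of Sinha. For semidefinite programs, the recent exponential lower bound for the matching polytope gives $2^{\Omega(k)}$, which does not grow with $n$ when $\varepsilon$ is fixed. We also show that semidefinite programs of subexponential size have an exponential integrality gap for minimum-cost perfect matching. The proof combines a dimension-free inequality for matrix square roots with an induction that writes a psd factorization exactly as a sum of squares whose high-degree terms are exponentially small.
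\end{abstract}

\section{Introduction}

\subsection{Preliminaries}

Many optimization algorithms work by writing a convex set as the projection of the feasible set of a small linear or semidefinite program. A convex set $K$ has a \emph{semidefinite lift of size $r$} if
\[ K=\pi(\bS^r_+\cap \mathcal L), \]
where $\bS^r_+$ is the cone of $r\times r$ real positive semidefinite (psd) matrices, $\mathcal L$ is an affine subspace and $\pi$ is an affine map. Replacing $\bS^r_+$ by $\RR^r_+$ gives \emph{linear lifts}, whose study goes back to Yannakakis \cite{Yan}. Fiorini et al.\ \cite{FMPTW} proved that linear lifts of the cut polytope have exponential size. As a step towards semidefinite lifts, Fawzi and Parrilo \cite{FP} extended this to lifts over $(\bS^d_+)^r$ with $d$ fixed, by generalizing an induction of Kaibel and Weltge \cite{KW}. Lee, Raghavendra and Steurer \cite{LRS} obtained superpolynomial bounds with no restriction on the blocks, and Kothari and Lin \cite{KL} recently announced exponential bounds for constraint satisfaction problems.

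This paper is about the \emph{matching polytope} $\MATCH(n)$, the convex hull of the incidence vectors of matchings in $K_n$. It is the basic example of a polytope over which optimization is easy but lifts are large. By Edmonds' theorem \cite{Edm} it is described by
\begin{equation}\label{eq:edmonds}
x\ge0,\qquad x(\partial v)\le 1\ \ (v\in[n]),\qquad x(E(U))\le\frac{|U|-1}{2}\ \ (U\subseteq[n],\ |U|\text{ odd}).
\end{equation}
Here $\partial v$ is the set of edges at $v$, and $E(U)$ is the set of edges inside $U$. Keeping only the odd sets of size at most $1+1/\varepsilon$ gives a $(1+\varepsilon)$-approximation of size $n^{O(1/\varepsilon)}$.

For linear programs this tradeoff is optimal. Rothvoss \cite{Rot} proved that exact lifts have size $2^{\Omega(n)}$. Braun and Pokutta \cite{BP} extended the bound to $\varepsilon=\Theta(1/n)$, and Sinha \cite{Sin} proved the tight bound $\binom{n}{\Omega(1/\varepsilon)}$ for $2/n\le\varepsilon\le1$.

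For semidefinite programs, Braun et al.\ \cite{BBH} proved an exponential bound under a symmetry assumption. A recent preprint of OpenAI \cite{OAI} removes this assumption. It shows that for every fixed $0<\rho<1$ the matrix $|M\cap\partial U|-1+\rho$, indexed by odd sets $U$ and perfect matchings $M$, has psd rank $2^{\Omega(n)}$. Applied to a clique on $\Theta(1/\varepsilon)$ vertices, this gives the bound $2^{\Omega(1/\varepsilon)}$ for $(1+\varepsilon)$-approximations with $\varepsilon\ge1/n$. To our knowledge this is the best previous bound. It leaves open that semidefinite programs of size $2^{O(1/\varepsilon)}n^{O(1)}$ suffice, in which case they would be far more efficient than linear programs. We rule this out and determine the tradeoff between size and accuracy.

\paragraph{Formal statement of result}
Call a convex set $K\supseteq\MATCH(n)$ an \emph{$\varepsilon$-relaxation} if, for every graph $G\subseteq K_n$,
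\[ x(E(G))\le(1+\varepsilon)\,\nu(G)\qquad\text{for all }x\in K, \]
where $\nu(G)$ is the size of a maximum matching of $G$. Every convex set between $\MATCH(n)$ and $(1+\varepsilon)\MATCH(n)$ is an $\varepsilon$-relaxation. Let $\sxc(n,\varepsilon)$ and $\xc(n,\varepsilon)$ be the smallest sizes of a semidefinite and of a linear lift of an $\varepsilon$-relaxation.

\begin{thm}[Main]\label{thm:main}
There are absolute constants $c,C>0$ such that the following holds. Let $n\ge3$, $0\le\varepsilon\le1$ and $k=\min(1/\varepsilon,n)$. Then
\[ \Big(\frac{2n}{k}\Big)^{ck}\ \le\ \sxc(n,\varepsilon)\ \le\ \xc(n,\varepsilon)\ \le\ \Big(\frac{2n}{k}\Big)^{Ck}. \]
\end{thm}

In particular $\sxc(n,\varepsilon)=n^{\Theta(1/\varepsilon)}$ for $\varepsilon\ge n^{-0.99}$, and there are no semidefinite $\varepsilon$-relaxations of size $f(\varepsilon)n^{O(1)}$ for any function $f$. Moreover, any approximation factor reached by a semidefinite program of size $r$ is reached by $r^{O(1)}$ of the inequalities \eqref{eq:edmonds}. For the block-diagonal lifts over $(\bS^d_+)^r$ studied in \cite{FP}, the theorem bounds $dr$ from below for every block size $d$.

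The lower bound comes from a stronger statement. The degree constraints alone give $x(E(U))\le|U|/2$. Small semidefinite programs cannot improve this on all odd sets of a given size, even by an exponentially small amount.

\begin{thm}\label{thm:odd}
There are absolute constants $c_0>0$, $C_0\ge2$ and $m_0$ such that the following holds. Let $m\equiv1\pmod 6$ satisfy $m_0\le m\le n/C_0$, and let $\delta>0$. Suppose that $K\supseteq\MATCH(n)$ has a semidefinite lift of size $r$, and that
\[ x(E(U))\le \frac m2-\delta\qquad\text{for all }x\in K\text{ and all }U\subseteq[n]\text{ with }|U|=m. \]
Then $r^2\ge\delta\,(n/m)^{c_0m}$.
\end{thm}

The mild dependence on $\delta$ has the following consequence. The case of constant $\alpha$ corresponds to the result of \cite{OAI} quoted above.

\begin{cor}\label{cor:mincost}
Let $K$ be a convex set that contains the perfect matchings of $K_{2n}$ and has a semidefinite lift of size $r$. Suppose that for all edge costs in $\{0,1\}$, every point of $K$ costs at least $1/\alpha$ times the minimum cost of a perfect matching. Then $\alpha r^2\ge2^{\Omega(n)}$.
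\end{cor}

\paragraph{Strategy of proof}
We follow the plan introduced in \cite{LRS}: extract from a small lift something close to a low-degree sum of squares, and contradict a degree lower bound, here that of Grigoriev \cite{Gri}. Two features of matchings obstruct this plan. First, the error has to be exponentially small, because the slack matrix has accurate entrywise approximations of subexponential psd rank \cite{KLW}. Second, a typical matching has no edge at all inside a given small set. A bound that grows with $n$ must therefore control the factorization on rare events.

We describe a matching by independent random maps, one for each vertex of a small hard graph, and we condition on one value of each map. The proof then has three parts.
\begin{enumerate}
\item We define a property of a single probability space, the \emph{Gram property}, and show by induction that it yields exact sum-of-squares representations on product spaces.
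\item We prove that random maps have this property. The quantity controlled is $\E\tr F^p$ with $p$ slightly larger than $1$.
\item We plant the hard graph in $K_n$. The two ends of a planted edge must share a random label, so the conditions on different maps are dependent. Taking $p$ close to $1$ makes the decay in the degree fast enough to pay for this dependence.
\end{enumerate}
The first two parts follow the pattern of \cite{KW,FP}, where an inequality for a single block of coordinates is iterated. The matrix analysis rests on an inequality of Ando \cite{And} and on the convexity underlying the matrix $\varphi$-entropies of Chen and Tropp \cite{CT}. We use nothing from the preprints \cite{OAI,KL}. We have not compared our method with their proofs, and we claim no priority for the bound $2^{\Omega(n)}$ on exact lifts.

\paragraph{Organization}
Section \ref{sec:defs} recalls how a lift gives a psd factorization, and Section \ref{sec:grigoriev} reviews the degree lower bound. Sections \ref{sec:induction}, \ref{sec:maps} and \ref{sec:plant} carry out the three parts above, after which we combine them. The appendices prove two known lemmas in the form that we need.

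\section{Proof of main result}

\subsection{Definitions}\label{sec:defs}

\paragraph{Lifts and psd factorizations}
A semidefinite lift yields a psd factorization of the slacks of valid inequalities \cite{GPT,FMPTW}. The factors can be rescaled to be bounded, an idea due to Bri\"et, Dadush and Pokutta \cite{BDP}. We use the following version.

\begin{lem}\label{lem:factor}
Let $K$ have a semidefinite lift of size $r$. Let $(x_M)$ be a finite nonempty family of points of $K$, and let $(h_U)$ be affine functions that are nonnegative on $K$ and satisfy $h_U(x_M)\le\beta$. Then there are $R\le r+1$ and matrices $A_U,B_M\in\bS^R_+$ with
\[ h_U(x_M)=\tr(A_UB_M),\qquad \tr A_U\le\beta,\qquad \tr B_M\le R. \]
\end{lem}

\begin{proof}
Write $K=\pi(\bS^r_+\cap\mathcal L)$. Passing to the smallest face of $\bS^r_+$ that contains $\bS^r_+\cap\mathcal L$, which is a psd cone of size at most $r$, we may assume that $\mathcal L$ meets the interior of the cone. Semidefinite duality then gives $A'_U\succeq0$ and $c_U\ge0$ such that $h_U(\pi(X))=\tr(A'_UX)+c_U$ on $\mathcal L$. Choose a feasible $X_M$ with $\pi(X_M)=x_M$, and put $A_U=A'_U\oplus c_U$ and $B_M=X_M\oplus1$.

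Compress all these matrices to the sum of the ranges of the $B_M$, and let $R$ be its dimension. Let $\bar B$ maximize the determinant on the convex hull of the $B_M$. Then $\bar B$ is positive definite. Replacing $B_M$ by $\bar B^{-1/2}B_M\bar B^{-1/2}$ and $A_U$ by $\bar B^{1/2}A_U\bar B^{1/2}$, we may assume $\bar B=I$. First-order optimality gives $\tr(B_M-I)\le0$. Finally, $\tr A_U=\tr(A_U\bar B)$ is a convex combination of the values $h_U(x_M)$.
\end{proof}

\paragraph{Some notations and terminology}
We write $\partial W$ for the set of edges with exactly one end in the vertex set $W$. The Frobenius norm is $\|X\|_F$, and $|Y|=(Y^2)^{1/2}$ for a symmetric matrix $Y$. The restriction of a tuple $a=(a_v)_{v\in V}$ to $S\subseteq V$ is $a_S$. Throughout the paper
\[ p=\frac{16}{15},\qquad\text{so that}\qquad p-1=\frac1{15},\quad 1-\frac1p=\frac1{16}. \]
The function $A\mapsto\tr A^p$ is convex on psd matrices. Hence
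\begin{equation}\label{eq:sum}
\tr(A_1+\dots+A_j)^p\le j^{\,p-1}\,(\tr A_1^p+\dots+\tr A_j^p)\qquad\text{for }A_1,\dots,A_j\succeq0.
\end{equation}

\subsection{Review of the degree lower bound of Grigoriev \cite{Gri}}\label{sec:grigoriev}

Let $H$ be a graph with vertex set $V$, and let $\cZ=\prod_{v\in V}\partial v$. In a point $z\in\cZ$, each vertex $v$ chooses an incident edge $z_v$. Let
\[ \mu(z)=\#\{e=uv\in E(H)\ :\ z_u=z_v=e\}. \]
The edges counted by $\mu$ form a matching, so $\mu\le(|V|-1)/2$ when $|V|$ is odd. For suitable graphs, low-degree sums of squares cannot prove any bound below $|V|/2$.

\begin{lem}\label{lem:pseudo}
There are constants $\gamma>0$ and $m_0$ such that for every $m\ge m_0$ with $m\equiv1\pmod6$ there are a graph $H$ on $m$ vertices, with all degrees in $\{2,3\}$, and a linear functional $\pE$ on the real functions on $\cZ$, with the following properties.
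\begin{itemize}
\item[(i)] $\pE\,1=1$, and $|\pE g|\le2^m\max_z|g(z)|$ for every $g$.
\item[(ii)] $\pE\,q^2\ge0$ if $q$ is a sum of functions that each depend on at most $\gamma m$ coordinates.
\item[(iii)] $\pE\,\mu=m/2$.
\end{itemize}
\end{lem}

This is Grigoriev's bound for parity equations on an expander, transferred to matchings by replacing vertices with triangles. See \cite{AR} for much more general results on sparse graphs. A proof is given in Appendix \ref{app:pseudo}.

\subsection{The Gram property and an induction lemma}\label{sec:induction}

Let $\Omega$ be a finite probability space, and let $\cA$ be a finite family of events of positive probability. Given a psd-valued function $F$ on $\Omega$, we want a single psd matrix from which all the conditional expectations $\E[F\mid a]$, $a\in\cA$, can be read. For a weight $w>0$ put
\[ u_a=e_*+w^{-1/2}e_a\ \in\ \RR^{\{*\}\cup\cA}, \]
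where $*$ is an additional index and $e_*,e_a$ are standard basis vectors.

\begin{defn}[\bf Gram property]
Let $w>0$ and $C\ge1$. The pair $(\Omega,\cA)$ has the \emph{$(w,C)$-Gram property} if for every $N$ and every $F:\Omega\to\bS^N_+$ there is a psd matrix $\Gamma$ on $\RR^N\otimes\RR^{\{*\}\cup\cA}$ such that
\begin{align}
(I\otimes u_a)^T\,\Gamma\,(I\otimes u_a)&=\E[F\mid a]\qquad\text{for all }a\in\cA,\label{eq:gram1}\\
\tr\Gamma^p&\le C\;\E\tr F^p.\label{eq:gram2}
\end{align}
\end{defn}

It is essential that $w$ and $C$ do not depend on $N$, because the matrices grow during the induction.

\begin{example}\label{ex:root}
Here is a general way to satisfy \eqref{eq:gram1}. Put
\[ G=\E F,\qquad G_a=\E[F\mid a],\qquad Y_a=G_a^{1/2}-G^{1/2}. \]
Let $Z$ be the block column with $G^{1/2}$ in position $*$ and $w^{1/2}Y_a$ in position $a$. Then $(I\otimes u_a)^TZ=G_a^{1/2}$, so $\Gamma=ZZ^T$ satisfies \eqref{eq:gram1}. Since $ZZ^T$ and $Z^TZ$ have the same nonzero eigenvalues,
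\begin{equation}\label{eq:exampletrace}
\tr\Gamma^p=\tr\Big(G+w\sum_{a\in\cA}Y_a^2\Big)^p.
\end{equation}
\end{example}

Now let $y=(y_v)_{v\in V}$ have the product distribution on $\Omega^V$. For $a\in\cA^V$ we write $\E[\,\cdot\mid a]$ for the expectation given that $y_v\in a_v$ for every $v$. The main result of this section is the following.

\begin{thm}\label{thm:induction}
Assume that $(\Omega,\cA)$ has the $(w,C)$-Gram property. Let $|V|=m$, and let $B:\Omega^V\to\bS^R_+$ satisfy $\tr B(y)\le R$ for all $y$. Then there are matrices $X_{S,\alpha}$, for $S\subseteq V$ and $\alpha\in\cA^S$, with $R$ rows and a common number of columns, such that
\begin{equation}\label{eq:exact}
\E[B\mid a]=\Big(\sum_{S\subseteq V}X_{S,a_S}\Big)\Big(\sum_{S\subseteq V}X_{S,a_S}\Big)^T\qquad\text{for all }a\in\cA^V,
\end{equation}
and
\begin{equation}\label{eq:mass}
\sum_{\alpha\in\cA^S}\|X_{S,\alpha}\|_F^2\ \le\ C^mR^2\Big(\frac{|\cA|^{1/16}}{w}\Big)^{|S|}\qquad\text{for all }S\subseteq V.
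\end{equation}
\end{thm}

The theorem follows from the next lemma, which trades the random variables for matrix indices one at a time.

\begin{lem}\label{lem:induction}
Assume that $(\Omega,\cA)$ has the $(w,C)$-Gram property. For every $N$ and every $B:\Omega^m\to\bS^N_+$ there is a psd matrix $\Gamma$ on $\RR^N\otimes(\RR^{\{*\}\cup\cA})^{\otimes m}$ such that $\tr\Gamma^p\le C^m\,\E\tr B^p$ and
\[ \E[B\mid a]=(I\otimes u_{a_1}\otimes\dots\otimes u_{a_m})^T\,\Gamma\,(I\otimes u_{a_1}\otimes\dots\otimes u_{a_m})\qquad\text{for all }a\in\cA^m. \]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:induction}]
For $m=0$ take $\Gamma=B$. Let $m\ge1$ and write $y=(y_1,y')$. For each fixed $y'$, apply the Gram property to $y_1\mapsto B(y_1,y')$, and call the resulting psd matrix $B'(y')$. Averaging \eqref{eq:gram2} over $y'$ gives $\E\tr(B')^p\le C\,\E\tr B^p$. The identity \eqref{eq:gram1} is linear in $B'(y')$, and $y'$ is independent of $y_1$. Therefore
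\[ \E[B\mid a_1,\dots,a_m]=(I\otimes u_{a_1})^T\;\E[B'\mid a_2,\dots,a_m]\;(I\otimes u_{a_1}). \]
Now apply the induction hypothesis to $B'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:induction}]
Take $\Gamma$ from Lemma \ref{lem:induction}. Since $\tr B^p\le(\tr B)^p$, we have $\tr\Gamma^p\le C^mR^p$. Write $\Gamma=ZZ^T$. An element of $(\{*\}\cup\cA)^V$ is the same as a pair $(S,\alpha)$ with $\alpha\in\cA^S$, where $S$ is the set of positions different from $*$. Let $Z_{S,\alpha}$ be the corresponding block of $R$ rows of $Z$, and put
\[ X_{S,\alpha}=w^{-|S|/2}Z_{S,\alpha}. \]
Expanding $\bigotimes_v(e_*+w^{-1/2}e_{a_v})$ gives \eqref{eq:exact}.

Fix $S$, and let $\Gamma_S$ be the principal submatrix of $\Gamma$ on all the blocks $(S,\alpha)$. It has size $R|\cA|^{|S|}$, and $\tr\Gamma_S^p\le\tr\Gamma^p$ by eigenvalue interlacing. H\"older's inequality for its eigenvalues gives
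\[ \sum_\alpha\|Z_{S,\alpha}\|_F^2=\tr\Gamma_S\le\big(R|\cA|^{|S|}\big)^{1/16}\,(C^mR^p)^{1/p}\le C^mR^2|\cA|^{|S|/16}. \]
This is \eqref{eq:mass}.
\end{proof}

\subsection{The Gram property for random maps}\label{sec:maps}

Let $\Omega=[b]^L$ be the uniform space of maps $y:[L]\to[b]$. We call the elements of $[L]$ \emph{slots}. Let $\cA=[L]\times[b]$, where $(s,i)$ stands for the event $y(s)=i$. In this section we prove the following.

\begin{thm}\label{thm:maps}
This pair $(\Omega,\cA)$ has the $(w,32)$-Gram property with $w=b^{-1}L^{-1/16}$.
\end{thm}

We bound \eqref{eq:exampletrace} by means of the Bregman divergence
\[ D(A,G)=\tr A^p-\tr G^p-p\,\tr\big(G^{p-1}(A-G)\big),\qquad A,G\succeq0. \]
We need two facts about it. The first is known \cite{CT,PV}, and a proof is in Appendix \ref{app:convex}.

\begin{lem}\label{lem:convex}
$D(A,G)$ is jointly convex in $(A,G)$.
\end{lem}

\begin{lem}\label{lem:root}
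For all $A,G\succeq0$ we have $\tr|A^{1/2}-G^{1/2}|^{2p}\le15\,D(A,G)$.
\end{lem}

\begin{proof}
We use the following inequality \cite{And}, \cite[Theorem X.1.3]{Bha}. For psd matrices $P,Q$, an exponent $0<\theta<1$, and any unitarily invariant norm,
\[ \|P^\theta-Q^\theta\|\le\big\|\,|P-Q|^\theta\big\|. \]
Take $P=A^{p/2}$, $Q=G^{p/2}$, $\theta=1/p$ and the Schatten $2p$-norm. This gives
\[ \tr|A^{1/2}-G^{1/2}|^{2p}\le\|A^{p/2}-G^{p/2}\|_F^2. \]
For real $a,g\ge0$ we have
\begin{equation}\label{eq:scalar}
(p-1)(a^{p/2}-g^{p/2})^2\le a^p-g^p-pg^{p-1}(a-g).
\end{equation}
Indeed, the right side minus the left side is $(2-p)a^p+2(p-1)a^{p/2}g^{p/2}-p\,ag^{p-1}$. This is nonnegative by the AM--GM inequality with weights $(2-p)/p$ and $2(p-1)/p$.

Let $(a_i,\phi_i)$ and $(g_j,\psi_j)$ be the eigenvalues and orthonormal eigenvectors of $A$ and $G$. Apply \eqref{eq:scalar} to $(a_i,g_j)$, multiply by $\langle\phi_i,\psi_j\rangle^2$, and sum over $i,j$. The result is $(p-1)\|A^{p/2}-G^{p/2}\|_F^2\le D(A,G)$.
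\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:maps}]
Let $F:\Omega\to\bS^N_+$, and use the notation of Example \ref{ex:root}. Consider the martingale $F_s=\E[F\mid y(1),\dots,y(s)]$, for $0\le s\le L$. The linear term of $D(F_s,F_{s-1})$ has mean zero, so
\[ \E\,D(F_s,F_{s-1})=\E\tr F_s^p-\E\tr F_{s-1}^p. \]
Given only that $y(s)=i$, the pair $(F_s,F_{s-1})$ has mean $(G_{(s,i)},G)$, by independence of the slots. Lemma \ref{lem:convex} and Jensen's inequality therefore give
\[ \frac1b\sum_{i\in[b]}D(G_{(s,i)},G)\le\E\tr F_s^p-\E\tr F_{s-1}^p. \]
The right side telescopes when summed over $s$. With Lemma \ref{lem:root} we obtain
\begin{equation}\label{eq:sumY}
\sum_{a\in\cA}\tr|Y_a|^{2p}\le15\,b\;\E\tr F^p.
\end{equation}
Now apply \eqref{eq:sum} twice to \eqref{eq:exampletrace}, and use \eqref{eq:sumY} and $\tr G^p\le\E\tr F^p$:
\[ \tr\Gamma^p\le2\Big(\tr G^p+w^p(Lb)^{p-1}\sum_a\tr|Y_a|^{2p}\Big)\le2\big(1+15\,w^pb^pL^{p-1}\big)\,\E\tr F^p. \]
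For our choice of $w$ we have $w^pb^pL^{p-1}=1$.
\end{proof}

\subsection{Planting the hard graph in $K_n$}\label{sec:plant}

In this section we prove Theorem \ref{thm:odd}. Let $H$, $\pE$, $\gamma$ and $m_0$ be as in Lemma \ref{lem:pseudo}, and let $V$ be the vertex set of $H$. Apply Lemma \ref{lem:factor} to the matchings $M$ of $K_n$ and the inequalities in the statement of the theorem. We obtain $R\le r+1$ and $A_U,B_M\in\bS^R_+$ such that, whenever $|U|=m$,
\begin{equation}\label{eq:slack}
\tr(A_UB_M)=\frac m2-\delta-|M\cap E(U)|,\qquad\tr A_U\le m,\qquad\tr B_M\le R.
\end{equation}
Put
\[ \lambda=\Big\lfloor\tfrac13\sqrt{n/m}\Big\rfloor,\qquad L=3\lambda,\qquad b=L^2. \]
We take $C_0$ large enough that $\lambda\ge(n/m)^{1/3}$. Since $mb\le n$, we can regard $V\times[b]$ as a set of vertices of $K_n$.

\paragraph{The matchings}
Give each $v\in V$ a map $y_v\in\Omega=[b]^L$. Name the slots of $v$ by the pairs $(e,\ell)$ with $e\in\partial v$ and $\ell\in[\lambda]$. If $v$ has degree two, the remaining slots are not used for edges. When all the maps $y_v$ are injective, let $M(y)$ consist of the edges
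\[ \big\{(u,y_u(e,\ell)),\ (v,y_v(e,\ell))\big\},\qquad e=uv\in E(H),\quad\ell\in[\lambda]. \]
This is a matching, by injectivity. Define $B(y)=B_{M(y)}$ in this case, and $B(y)=0$ otherwise.

Given the value at any one slot, a random map is injective with probability
\[ \kappa=\prod_{j=1}^{L-1}\Big(1-\frac jb\Big)\ge1-\frac{L^2}{2b}=\frac12. \]
This number does not depend on the slot or on the value.

Apply Theorems \ref{thm:induction} and \ref{thm:maps} to $B$. Here $|\cA|=L^3$, so $|\cA|^{1/16}/w=bL^{1/4}$. We obtain matrices $X_{S,\alpha}$ that satisfy \eqref{eq:exact} and
\begin{equation}\label{eq:mass2}
\sum_{\alpha\in\cA^S}\|X_{S,\alpha}\|_F^2\le32^mR^2\,(bL^{1/4})^{|S|}.
\end{equation}

\paragraph{The odd sets}
Let $\omega$ consist of a position $i_v\in[b]$ for each vertex $v$ of $H$ and a label $\ell_e\in[\lambda]$ for each edge $e$ of $H$, all independent and uniform. For $z\in\cZ$ define
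\[ U(\omega)=\{(v,i_v):v\in V\},\qquad a_v(\omega,z)=\big((z_v,\ell_{z_v}),\,i_v\big)\in\cA. \]
Thus the event $a_v$ places the vertex $(v,i_v)$ of $U$ in the slot $(z_v,\ell_{z_v})$.

\begin{lem}\label{lem:vectors}
There are a finite-dimensional Euclidean space and vectors $W_S(z)$ in it, for $S\subseteq V$ and $z\in\cZ$, such that $W_S(z)$ depends only on $z_S$ and
\[ \kappa^m\Big(\frac m2-\delta-\mu(z)\Big)=\Big\|\sum_{S\subseteq V}W_S(z)\Big\|^2,\qquad \|W_S(z)\|^2\le m\,64^mR^2\,\lambda^{-|S|/4}. \]
\end{lem}

\begin{proof}
Fix $\omega$ and $z$, and condition $y$ on $a=a(\omega,z)$. With probability $\kappa^m$ all the maps are injective. In that case $(z_v,\ell_{z_v})$ is the only slot that $y_v$ sends to $i_v$. So the edge of $M(y)$ indexed by $e=uv$ and $\ell$ lies inside $U(\omega)$ exactly when $z_u=z_v=e$ and $\ell=\ell_e$. Hence $|M(y)\cap E(U(\omega))|=\mu(z)$. By \eqref{eq:slack} and \eqref{eq:exact},
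\begin{equation}\label{eq:identity}
\kappa^m\Big(\frac m2-\delta-\mu(z)\Big)=\tr\big(A_{U(\omega)}\,\E[B\mid a]\big)=\Big\|\sum_SA_{U(\omega)}^{1/2}X_{S,a_S(\omega,z)}\Big\|_F^2.
\end{equation}
Consider the space of matrix-valued functions of $\omega$, with squared norm $\E_\omega\|\cdot\|_F^2$. Let $W_S(z)$ be the function
\[ \omega\mapsto A_{U(\omega)}^{1/2}X_{S,a_S(\omega,z)}. \]
It depends on $z$ only through $z_S$. Averaging \eqref{eq:identity} over $\omega$ proves the identity in the lemma.

For the bound, fix $z$ and $S$. The tuple $a_S(\omega,z)$ determines $i_v$ and $\ell_{z_v}$ for all $v\in S$. An edge has only two ends, so there are at least $|S|/2$ distinct edges $z_v$ with $v\in S$. Therefore
\[ \Pr_\omega[a_S(\omega,z)=\alpha]\le b^{-|S|}\lambda^{-|S|/2}\qquad\text{for every }\alpha\in\cA^S. \]
The matrices $X_{S,\alpha}$ do not depend on $\omega$. Using $A_U\preceq mI$, \eqref{eq:mass2} and $L=3\lambda$, we get
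\[ \|W_S(z)\|^2\le m\,32^mR^2\,\big(L^{1/4}\lambda^{-1/2}\big)^{|S|}\le m\,64^mR^2\,\lambda^{-|S|/4}.\qedhere \]
\end{proof}

\begin{rem}
The last step explains the choice of $p$. For general $p$, the factor $L^{1/4}$ in \eqref{eq:mass2} becomes $L^{4(1-1/p)}$. It has to be much smaller than $\lambda^{1/2}$, which is one endpoint's share of a label.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
By Lemma \ref{lem:vectors} we can write
\[ \kappa^m\Big(\frac m2-\delta-\mu(z)\Big)=\Big\|\sum_{|S|\le\gamma m}W_S(z)\Big\|^2+g(z), \]
where $g(z)$ is the sum of $\langle W_S(z),W_T(z)\rangle$ over the pairs with $\max(|S|,|T|)>\gamma m$. There are at most $4^m$ such pairs, so the Cauchy--Schwarz inequality gives
\[ |g(z)|\le4^m\,m\,64^mR^2\lambda^{-\gamma m/8}. \]
Apply $\pE$. The left side becomes $-\kappa^m\delta$, by Lemma \ref{lem:pseudo}(i) and (iii). In an orthonormal basis, the squared norm is a sum of squares of the kind in Lemma \ref{lem:pseudo}(ii), so its value is nonnegative. Hence
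\[ 2^{-m}\delta\le\kappa^m\delta\le|\pE g|\le2^m\,4^m\,m\,64^mR^2\lambda^{-\gamma m/8}. \]
Since $m\le2^m$, $R\le2r$ and $\lambda\ge(n/m)^{1/3}$, this gives $\delta\le2^{13m}r^2(n/m)^{-\gamma m/24}$. Choose $C_0$ so that also $C_0^{\gamma/48}\ge2^{13}$. The theorem follows with $c_0=\gamma/48$.
\end{proof}

\paragraph{Putting things together}
It remains to choose $m$ and $\delta$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $K$ be an $\varepsilon$-relaxation with a semidefinite lift of size $r$. Since $K$ has dimension $\binom n2$, we have $\binom{r+1}2\ge\binom n2$. Thus
\begin{equation}\label{eq:trivial}
r\ge n-1\ge\max\{2,(2n)^{1/3}\}.
\end{equation}
Let $k_0=2C_0\max(m_0,6)$. If $k<k_0$, then \eqref{eq:trivial} gives the lower bound for any $c\le1/(3k_0)$.

If $k\ge k_0$, let $m$ be the largest integer with $m\equiv1\pmod6$ and $m\le k/C_0$. Then $m\ge k/(2C_0)\ge m_0$, $m\le n/C_0$ and $\varepsilon m\le1/2$. Apply the definition of an $\varepsilon$-relaxation to the clique on a set $U$ of size $m$. For $x\in K$ this gives
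\[ x(E(U))\le(1+\varepsilon)\frac{m-1}2\le\frac m2-\frac14. \]
Theorem \ref{thm:odd} and \eqref{eq:trivial} now give
\[ r^4\ge4r^2\ge(n/m)^{c_0m}\ge(2n/k)^{c_0k/(2C_0)}. \]
This proves the lower bound.

The middle inequality holds because a linear lift is a diagonal semidefinite lift. The upper bound is the standard one. Keep in \eqref{eq:edmonds} only the odd sets with $|U|\le k+1$. If a larger odd set $U$ exists, then $k=1/\varepsilon$, and the degree constraints give
\[ x(E(U))\le\frac{|U|}2\le(1+\varepsilon)\frac{|U|-1}2. \]
So the resulting polytope lies in $(1+\varepsilon)\MATCH(n)$. It has at most $n^2+(n+1)(en/k)^k$ inequalities. This is $(2n/k)^{O(k)}$, because $(2n/k)^k\ge2n$ for $1\le k\le n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mincost}]
Intersect $K$ with the equations $x(\partial v)=1$, which does not increase the size of the lift. For an odd set $U$, give cost $1$ to the edges of $\partial U$ and cost $0$ to the others. Every perfect matching costs at least $1$, so $x(\partial U)\ge1/\alpha$ on $K$. By the degree equations, $x(E(U))\le|U|/2-1/(2\alpha)$.

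Project $K$ onto the edges among the first $n$ vertices. The projection contains $\MATCH(n)$, because a matching on these vertices extends to a perfect matching of $K_{2n}$ with no further edge among them. For large $n$, apply Theorem \ref{thm:odd} with $\delta=1/(2\alpha)$ and the largest admissible $m$. This gives $2\alpha r^2\ge2^{c_0m}$ with $m=\Omega(n)$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:pseudo}}\label{app:pseudo}

Write $m=3t+1$ with $t$ even. For all large even $t$ there are cubic graphs on $t$ vertices whose edge expansion is at least an absolute positive constant \cite{Bol}. Subdivide one edge of such a graph. We obtain a connected graph $J$ with an odd number $N=t+1$ of vertices and at most $m$ edges, such that
\[ |\partial W|\ge h\min(|W|,N-|W|)\qquad\text{for all }W\subseteq V(J), \]
where $h>0$ is an absolute constant.

\paragraph{The functional}
For $T\subseteq E(J)$ and $\xi\in\{0,1\}^{E(J)}$, let $\chi_T(\xi)=\prod_{e\in T}(-1)^{\xi_e}$. Every cut of $J$, including the empty one, equals $\partial W$ for a unique $W$ with $|W|<N/2$. Define a linear functional $\Lambda$ by
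\[ \Lambda(\chi_T)=\begin{cases}(-1)^{|W|}&\text{if }T=\partial W\text{ with }|W|<N/2,\\ 0&\text{if $T$ is not a cut.}\end{cases} \]
Let $\Delta=hN/10$. For large $m$, the functional has the following three properties.
\begin{itemize}
\item[(a)] $\Lambda(1)=1$ and $|\Lambda(g)|\le2^m\max|g|$. This holds because $g$ has at most $2^m$ Fourier coefficients, each bounded by $\max|g|$.

\item[(b)] $\Lambda(q^2)\ge0$ if $\deg q\le\Delta$. To see this, call two edge sets of size at most $\Delta$ equivalent if their symmetric difference is a cut. Then $\Lambda(\chi_T\chi_{T'})=0$ for inequivalent sets. In each class fix $T_0$, and write $T\triangle T_0=\partial W_T$ with $|W_T|\le2\Delta/h=N/5$. For $T,T'$ in the same class we have $T\triangle T'=\partial(W_T\triangle W_{T'})$ and $|W_T\triangle W_{T'}|<N/2$. Hence $\Lambda(\chi_T\chi_{T'})=(-1)^{|W_T|}(-1)^{|W_{T'}|}$. So the matrix $(\Lambda(\chi_T\chi_{T'}))$ is block-diagonal with psd blocks of rank one.

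\item[(c)] Let $o_u=(1-\chi_{\partial u})/2$ be the indicator that an odd number of the edges at $u$ have $\xi_e=1$. Then $\Lambda(q\,(1-o_u))=0$ if $\deg q\le\Delta$. It suffices to check that $\Lambda(\chi_T)+\Lambda(\chi_{T\triangle\partial u})=0$ for $|T|\le\Delta$. If $T$ is not a cut, both terms vanish. Otherwise $T=\partial W$ with $|W|\le N/10$, and passing to $W\triangle\{u\}$ changes the sign.
\end{itemize}

\paragraph{The graph $H$}
Replace each vertex of degree three in $J$ by a triangle, and attach its three edges to the three corners. The resulting graph $H$ has $m$ vertices. Each vertex of $H$ has a \emph{parent}, the vertex of $J$ from which it came.

Given $\xi$, define $z(\xi)\in\cZ$ as follows. A vertex of $H$ chooses an incident edge $e\in E(J)$ with $\xi_e=1$, if it has one. A corner with no such edge chooses a triangle edge leading to another corner with no such edge, if there is one. Ties and remaining choices are settled by a fixed order of the edges. Thus $z_v(\xi)$ depends only on the at most three variables at the parent of $v$. Put
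\[ \pE g=\Lambda(g\circ z). \]
Property (i) follows from (a). Since $m\le3N$, property (ii) follows from (b) with $\gamma=h/90$.

For (iii), let $g_v(\xi)$ be the indicator that the edge chosen by $v$ is not chosen by its other end. Then $m-2\mu(z(\xi))=\sum_vg_v(\xi)$. The vertex $v$ and its neighbors have at most three distinct parents $u_1,\dots,u_j$, and $g_v$ depends only on the at most nine variables at these parents.

Suppose that $o_{u_1}=\dots=o_{u_j}=1$. In each of the corresponding triangles, either no corner or exactly two corners have $\xi_e=0$, and in the second case these two choose each other. If the subdividing vertex is among the parents, it has exactly one edge with $\xi_e=1$. It follows that the choice of $v$ is returned, so $g_v=0$. Therefore
\[ g_v=g_v\,(1-o_{u_1}\cdots o_{u_j})=\sum_{i=1}^jg_v\,o_{u_1}\cdots o_{u_{i-1}}\,(1-o_{u_i}). \]
Once $\Delta\ge9$, property (c) gives $\Lambda(g_v)=0$. Hence $\pE\mu=m/2$.\qed

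\section{Proof of Lemma \ref{lem:convex}}\label{app:convex}

By continuity it suffices to consider positive definite matrices. For $P\succ0$ and symmetric $Y$, let $Q(P,Y)$ be the second derivative of $t\mapsto\tr(P+tY)^p$ at $t=0$. Taylor's formula gives
\[ D(A,G)=\int_0^1(1-t)\,Q\big(G+t(A-G),\,A-G\big)\,dt, \]
so it is enough to show that $Q$ is jointly convex. In an eigenbasis of $P$, with eigenvalues $\rho_i$, the divided-difference formula for the derivative of $P^{p-1}$ gives
\[ Q(P,Y)=p(p-1)\sum_{i,j}Y_{ij}^2\int_0^1\big(\sigma\rho_i+(1-\sigma)\rho_j\big)^{p-2}\,d\sigma. \]
Since $1<p<2$, there is $c_p>0$ such that $x^{p-2}=c_p\int_0^\infty\tau^{p-2}(x+\tau)^{-1}d\tau$ for all $x>0$. Let $\mathcal T_{P,\sigma,\tau}$ be the operator $X\mapsto\sigma PX+(1-\sigma)XP+\tau X$ on square matrices with the trace inner product. It is positive definite and affine in $P$, and
\[ Q(P,Y)=p(p-1)c_p\int_0^1\!\!\int_0^\infty\tau^{p-2}\,\big\langle Y,\mathcal T_{P,\sigma,\tau}^{-1}Y\big\rangle\,d\tau\,d\sigma. \]
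Finally,
\[ \big\langle Y,\mathcal T_{P,\sigma,\tau}^{-1}Y\big\rangle=\sup_X\ \big(2\langle X,Y\rangle-\langle X,\mathcal T_{P,\sigma,\tau}X\rangle\big) \]
is a supremum of affine functions of $(P,Y)$, and so is jointly convex.\qed

\end{document}
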